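\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\renewcommand{\theenumi}{{\upshape(\roman{enumi})}}
\renewcommand{\labelenumi}{\theenumi}
\numberwithin{equation}{section}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}

\newcommand\Q{\mathbb{Q}}
\newcommand\A{\mathbb{A}}
\newcommand\PP{\mathbb{P}}
\newcommand\Gm{\mathbb{G}_m}
\newcommand\sO{\mathcal{O}}
\newcommand\sF{\mathcal{F}}
\newcommand\sL{\mathcal{L}}
\newcommand\sN{\mathcal{N}}
\newcommand\sQ{\mathcal{Q}}
\newcommand\sS{\mathcal{S}}
\newcommand\sV{\mathcal{V}}
\newcommand\fg{\mathfrak{g}}
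\newcommand\fh{\mathfrak{h}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fm{\mathfrak{m}}
\newcommand\red{\mathrm{red}}
\newcommand\GL{\mathrm{GL}}
\newcommand\SL{\mathrm{SL}}
\newcommand\PGL{\mathrm{PGL}}
\newcommand\gw{w_{\mathrm{gen}}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Complete rational curves]{Complete rational curves on homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bien, Borel and Koll\'ar related epimorphic subgroups of linear algebraic
groups to rational curves. We show that if a homogeneous space has no
non-constant regular functions, then any finite set of its points lies on a
complete rational curve. This holds in every characteristic. As applications,
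induction from an epimorphic subgroup preserves finite-dimensionality over any
field, and a homogeneous space without complete rational curves is
quasi-affine.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected linear algebraic group over an algebraically closed
field $k$, let $H\subseteq G$ be a closed subgroup and let $X=G/H$. If $H$ is
parabolic, then every regular function on $X$ is constant. Many other subgroups
have this property, for example the radical of a proper parabolic subgroup of
$\SL_3$. Bien and Borel~\cite{BB1} call them \emph{epimorphic}, because
$\Gamma(X,\sO_X)=k$ holds exactly when $H\to G$ is an epimorphism of linear
algebraic groups.

For an epimorphic subgroup the variety $X$ is usually not complete, and there
are two basic questions about how closely it resembles a flag variety.
\begin{enumerate}
\item Is the induced module $\ind_H^G M$ finite-dimensional for every
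  finite-dimensional $H$-module $M$?
\item Can any two points of $X$ be joined by \emph{complete} rational curves
  contained in $X$?
\end{enumerate}
These questions go back to Bien--Borel~\cite{BB2} and
Bien--Borel--Koll\'ar~\cite{BBK}, where positive answers are obtained under
additional hypotheses on $H$. The second property implies the first, and both
force $H$ to be epimorphic. For further background, see~\cite[\S23]{Grosshans}
and, for group schemes over arbitrary fields, \cite{Brion}.

The first question is delicate since rings of invariants of unipotent subgroups
need not be finitely generated. In the second, completeness is the whole
difficulty: $X$ is always unirational, but the curves have to avoid the
boundary of a compactification. Our main result answers both questions, for all
subgroup schemes and in all characteristics.

\begin{theorem*}
Let $G$ be a connected linear algebraic group, let $H\subseteq G$ be a closed
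subgroup scheme and let $X=G/H$. The following are equivalent.
\begin{enumerate}
\item $\Gamma(X,\sO_X)=k$.
\item Given distinct points $p_1,\dots,p_m\in\PP^1$ and arbitrary points
  $x_1,\dots,x_m\in X$, there is a morphism $f\colon\PP^1\to X$ with
  $f(p_i)=x_i$ for all $i$.
\item $\Gamma(X,\sF)$ is finite-dimensional for every vector bundle $\sF$ on
  $X$.
\end{enumerate}
\end{theorem*}

When $H$ is smooth we also determine when $X$ contains a very free curve. This
happens if and only if $\Gamma(X,\sO_X)=k$ and $\Gamma(X,\Omega^1_X)=0$
(Theorem~\ref{T:very-free}). In characteristic zero the second condition
follows from the first. In positive characteristic it does not
(Example~\ref{E:forms}), but it can be arranged on a finite covering
(Proposition~\ref{P:covering}).

The theorem also has consequences for subgroups that are not epimorphic. Two
points of a homogeneous space lie on a complete rational curve unless a regular
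function separates them, and the space is quasi-affine unless it contains such
a curve (Theorem~\ref{T:affinization}).

The idea of the proof is to construct a torsor before constructing a curve. A
morphism $\PP^1\to G/H$ is an $H$-torsor on $\PP^1$ together with a
trivialization of the induced $G$-torsor. We first ignore the trivialization
and look for an $H$-torsor whose associated bundle with fiber $\fg/\fh$ is
ample. Theorem~\ref{T:ample} gives a numerical criterion for the existence of
such a torsor, valid for any representation. The torsor is built by general
Hecke modifications. Their effect on a subbundle is controlled by a
supermodular function on subspaces, whose smallest maximizer is unique and
therefore a subrepresentation (Lemma~\ref{L:main}). Ampleness then allows us to
deform the torsor until the induced $G$-torsor is trivial.

Several of the tools are classical. The two uniqueness arguments are modeled on
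that of Harder--Narasimhan~\cite{HN}. Making a normal bundle positive by
general modifications is familiar from the work of
Koll\'ar--Miyaoka--Mori~\cite{KMM} and Graber--Harris--Starr~\cite{GHS}.
Drinfeld--Simpson~\cite{DS} deformed sufficiently positive reductions of a
torsor in the case of a Borel subgroup.

Section~\ref{S:sections} collects the deformation theory that we need.
Sections~\ref{S:weights} and~\ref{S:ample} contain the criterion for ample
torsors. Section~\ref{S:insep} deals with inseparability. The main theorem is
proved in Section~\ref{S:curves} and applied in Section~\ref{S:applications}.

Unless otherwise stated, $k$ is algebraically closed and points are $k$-points.
Linear algebraic groups are smooth and affine, whereas subgroup schemes may be
non-reduced. We write $\fg$ and $\fh$ for the Lie algebras of $G$ and $H$, and
$X^*(G)$ for the character group. The standard theory of linear algebraic
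groups is used as in~\cite{Springer}.

\section{Deformations of sections}\label{S:sections}

The results of this section are known, cf.~\cite{KMM,Kollar,BBK}. We give the
short proofs to make it clear that completeness of the target is never used.

A vector bundle $\sV$ on $\PP^1$ is a direct sum of line bundles. It is ample
if all of them have positive degree or, equivalently, if
$H^1(\PP^1,\sV(-2))=0$. This is an open condition in families. A morphism
$f\colon\PP^1\to X$ to a smooth variety is \emph{very free} if $f^*T_X$ is
ample.

\begin{lemma}[{cf.~\cite[II.1.7]{Kollar}}]\label{L:sections}
Let $S$ be a variety, let $C\to S$ be a flat projective family of reduced
curves and let $Y\to C$ be smooth and quasi-projective. Let $B\subseteq C$ be a
finite, possibly empty, disjoint union of sections of the smooth locus of
$C\to S$ and let $\beta\colon B\to Y$ be a $C$-morphism.
\begin{enumerate}
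\item The sections of $Y_s\to C_s$ that extend $\beta_s$ are parameterized by
  a scheme $\Sec$, locally of finite type over $S$.
\item Let $\sigma$ be such a section and let $N_\sigma=\sigma^*T_{Y/C}$. If
  $H^1(C_s,N_\sigma(-B_s))=0$, then $\Sec\to S$ is smooth at $\sigma$. In
  particular, the image of every neighborhood of $\sigma$ contains a dense open
  subset of $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first statement follows from the existence of Hilbert schemes~\cite{FGA}.
For the second, consider a small extension of artinian local $S$-schemes with
ideal $J$ and a deformation of $\sigma$ over the smaller one. Since $Y\to C$ is
smooth, liftings that agree with $\beta$ exist locally on $C_s$. They form a
torsor under $N_\sigma(-B_s)\otimes_k J$, which is trivial by assumption.
\end{proof}

\begin{lemma}\label{L:sweep}
Let $X$ be a smooth quasi-projective variety and let $f\colon\PP^1\to X$ be
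very free. Let $\sF$ be a vector bundle on $X$ and let $a$ be an integer such
that every summand of $f^*\sF$ has degree at most $a$. Then for all $z$ in a
dense open subset of $X$, there is a very free morphism $g\colon\PP^1\to X$
such that $g(0)=f(0)$, $g(\infty)=z$ and every summand of $g^*\sF$ has degree
at most $a$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{L:sections} with $S=X$, $C=\PP^1\times S$, $Y=C\times X$ and
$B=\{0,\infty\}\times S$, where $\beta$ prescribes the values $f(0)$ and $z$
over $z\in S$. It applies to the graph of $f$ since $H^1(\PP^1,f^*T_X(-2))=0$.
The conditions $H^1(\PP^1,g^*T_X(-2))=0$ and $H^0(\PP^1,g^*\sF(-a-1))=0$ hold
in a neighborhood of this point of $\Sec$.
\end{proof}

\begin{proposition}\label{P:bound}
Let $X$, $f$, $\sF$ and $a$ be as in Lemma~\ref{L:sweep} and let $d=\dim X$. If
$a<0$, then $\Gamma(X,\sF)=0$. If $a\geq 0$, then
\[
\dim_k\Gamma(X,\sF)\leq\rk(\sF)\binom{a+d}{d}.
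\]
\end{proposition}
\begin{proof}
We may assume that $a\geq -1$. Let $x=f(0)$ and let $u$ be a global section
whose germ at $x$ lies in $\fm_x^{a+1}\sF_x$. For $g$ as in the lemma, $g^*u$
vanishes to order at least $a+1$ at $0$ and is therefore zero. Thus $u$
vanishes on a dense open subset, so $u=0$. This shows that $\Gamma(X,\sF)$
injects into $\sF_x/\fm_x^{a+1}\sF_x$.
\end{proof}

\begin{proposition}\label{P:interpolation}
Let $X$ be a homogeneous space of a connected linear algebraic group. Assume
that there is a very free morphism $\PP^1\to X$. Then, given distinct points
$p_1,\dots,p_m\in\PP^1$ and points $x_1,\dots,x_m\in X$, there is a morphism
$f\colon\PP^1\to X$ with $f(p_i)=x_i$ for all $i$.
\end{proposition}
\begin{proof}
By homogeneity, every $x_i$ is the image of $0$ under a very free morphism.
Lemma~\ref{L:sweep}, with $\sF=0$, gives a point $z\in X$ and very free
morphisms $g_i$ with $g_i(0)=x_i$ and $g_i(\infty)=z$.

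Let $C\to\A^1$ be the blow-up of $\PP^1\times\A^1$ in the points $(p_i,0)$ and
let $B$ be the union of the strict transforms of the sections
$\{p_i\}\times\A^1$. The fiber $C_0$ consists of the strict transform $D$ of
$\PP^1\times\{0\}$ and the exceptional curves $D_1,\dots,D_m$. Identify $D_i$
with $\PP^1$ so that it meets $B$ at $0$ and $D$ at $\infty$. Let
$g\colon C_0\to X$ be equal to $g_i$ on $D_i$ and constant with value $z$ on
$D$. We have an exact sequence
\[
0\to\bigoplus_i g_i^*T_X(-2)\to g^*T_X(-B_0)\to T_{X,z}\otimes_k\sO_D\to 0,
\]
so $H^1(C_0,g^*T_X(-B_0))=0$. Now apply Lemma~\ref{L:sections} to
$Y=C\times X$, with $\beta$ prescribing the value $x_i$ on the $i$th section. A
point of $\Sec$ over some $s\neq 0$ is the required morphism.
\end{proof}

\section{Generic weights of subspaces}\label{S:weights}

Throughout this section and the next, $H$ is a connected linear algebraic group
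and $V$ is a finite-dimensional $H$-module.

\begin{definition}
A cocharacter $\lambda\colon\Gm\to H$ is \emph{$V$-positive} if
$\langle\det Q,\lambda\rangle>0$ for every non-zero quotient $H$-module $Q$ of
$V$.
\end{definition}

A $V$-positive cocharacter may well have negative weights on $V$. Fix a
cocharacter $\lambda$, let $V=\bigoplus_i V_i$ be its weight decomposition and
let $V^{\geq i}=\bigoplus_{j\geq i}V_j$. The \emph{weight} of a linear subspace
$W\subseteq V$ is
\[
w(W)=\sum_i i\cdot\dim\frac{W\cap V^{\geq i}}{W\cap V^{\geq i+1}}.
\]
This is the sum of $\dim W$ of the weights of $V$, counted with multiplicity.
Hence
\begin{equation}\label{E:c}
w(V)-w(W)\geq -c,\qquad\text{where } c=\sum_i|i|\dim V_i.
\end{equation}
Let $r=\dim W$. Choosing a basis of $W$ adapted to the filtration, we see that
$w(W)$ is the lowest weight of $\lambda$ that occurs in a generator of the line
$\bigwedge^rW\subseteq\bigwedge^rV$. In particular,
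$w(W)=\langle\det W,\lambda\rangle$ if $W$ is a submodule.

If all weights of $V$ are at least $-N$, then
\begin{equation}\label{E:w}
w(W)=-N\dim W+\sum_{i>-N}\dim(W\cap V^{\geq i}).
\end{equation}
Since $(W+W')\cap V^{\geq i}$ contains $W\cap V^{\geq i}+W'\cap V^{\geq i}$, it
follows that $w$ is supermodular:
\begin{equation}\label{E:supermodular}
w(W\cap W')+w(W+W')\geq w(W)+w(W').
\end{equation}
Formula~\eqref{E:w} also shows that $h\mapsto w(h^{-1}W)$ is upper
semicontinuous on the irreducible variety $H$. It is thus constant on a dense
open subset. We call this constant the \emph{generic weight} $\gw(W)$.

Positivity is a condition on submodules only. The following lemma extends it to
all subspaces.

\begin{lemma}\label{L:main}
If $\lambda$ is $V$-positive, then $\gw(W)<w(V)$ for every linear subspace
$W\subsetneq V$.
\end{lemma}
\begin{proof}
The function $\gw$ is supermodular: apply~\eqref{E:supermodular} to $h^{-1}W$
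and $h^{-1}W'$ for an element $h$ that is general for all four subspaces.
Therefore the subspaces at which $\gw$ attains its maximum are closed under
intersection, and there is a unique smallest one, say $W_0$. As
$\gw(hW)=\gw(W)$ for all $h\in H(k)$, uniqueness implies that $W_0$ is an
$H$-submodule. Consequently,
\[
\langle\det(V/W_0),\lambda\rangle=\gw(V)-\gw(W_0)\leq 0.
\]
Since $\lambda$ is $V$-positive, this forces $W_0=V$. Hence $V$ is the only
subspace at which the maximum is attained, and the maximum is $w(V)$.
\end{proof}

\begin{example}
It is necessary to translate $W$. Let $H\subseteq\GL_2$ be the upper triangular
subgroup, let $V=k^2$ and let $\lambda(z)=\diag(z^{-1},z^2)$. The non-zero
quotients $V$ and $V/ke_1$ have determinants of weight $1$ and $2$, so
$\lambda$ is $V$-positive. For $W=ke_2$ we have $w(W)=2>w(V)$, whereas
$\gw(W)=-1$.
\end{example}

\section{Existence of ample torsors}\label{S:ample}

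If $E$ is a right $H$-torsor, then $E(V)=E\times^HV$ denotes the associated
vector bundle. Let $t$ be the coordinate on $\A^1\subseteq\PP^1$ and let
$K=k(t)$. All the torsors that we construct are of the following form.

\begin{construction}\label{C:gluing}
Let $a_1,\dots,a_n\in\A^1$ be distinct and let
$U=\A^1\smallsetminus\{a_1,\dots,a_n\}$. The open subsets $U_0=U\cup\{\infty\}$
and $U_i=U\cup\{a_i\}$ cover $\PP^1$, and any two of them intersect in $U$.
Given morphisms $\gamma_1,\dots,\gamma_n\colon U\to H$, there is thus an
$H$-torsor $E$ on $\PP^1$ with sections $e_i$ over $U_i$ such that
$e_i=e_0\gamma_i$ over $U$. In the same way, morphisms $U\times S\to H$ define
a torsor on $\PP^1\times S$.

The section $e_0$ identifies the generic fiber of $E(V)$ with
$V_K=V\otimes_kK$. The stalk of $E(V)$ at $a_i$ is then the lattice
$\gamma_i(V\otimes_k\sO_{\PP^1,a_i})$, and its stalk at any other point $a$ is
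$V\otimes_k\sO_{\PP^1,a}$.

We say that $E$ is \emph{of type $\lambda$} if
$\gamma_i=h_i\lambda(t-a_i)^{-1}$ for some $h_1,\dots,h_n\in H(k)$. Adding one
more pair $(a,h)$ to the list of pairs $(a_i,h_i)$ gives a new torsor of type
$\lambda$, the \emph{modification} of $E$ by $(a,h)$.
\end{construction}

Let $E$ be of type $\lambda$. Every $K$-subspace $W\subseteq V_K$ is the
generic fiber of a unique subbundle $\sS_E(W)\subseteq E(V)$. We denote the
quotient bundle by $\sQ_E(W)$.

\begin{lemma}\label{L:modification}
Let $E'$ be the modification of $E$ by $(a,h)$, let $W\subseteq V_K$ be a
subspace and let $W(a)\subseteq V$ be the fiber of $\sS_E(W)$ at $a$. Then
\[
\deg\sQ_{E'}(W)-\deg\sQ_E(W)\geq w(V)-w\bigl(h^{-1}W(a)\bigr).
\]
\end{lemma}
\begin{proof}
Let $r=\dim W$ and let $\omega\in\bigwedge^rV\otimes_k\sO_{\PP^1,a}$ generate
$\det\sS_E(W)$ at $a$. Then $\omega(a)$ generates $\bigwedge^rW(a)$. The line
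bundles $\det\sS_E(W)$ and $\det\sS_{E'}(W)$ agree away from $a$. The
difference of their degrees is therefore the order of $\omega$ at $a$ as a
rational section of the line subbundle
$\det\sS_{E'}(W)\subseteq\bigwedge^rE'(V)$. Let $h^{-1}\omega=\sum_i\omega_i$
be the decomposition according to the weights of $\lambda$ on $\bigwedge^rV$.
We obtain
\[
\deg\sS_{E'}(W)-\deg\sS_E(W)=\ord_a\bigl(\lambda(t-a)h^{-1}\omega\bigr)
=\min_i\,(i+\ord_a\omega_i).
\]
The right-hand side is at most the least $i$ with $\omega_i(a)\neq 0$, which is
$w(h^{-1}W(a))$. For $W=V_K$ it equals $w(V)$. The lemma follows by
subtraction.
\end{proof}

If $\lambda$ is $V$-positive, Lemmas~\ref{L:main} and~\ref{L:modification} show
that a general modification increases the degree of any given non-zero quotient
bundle. There are infinitely many quotient bundles, however, and the degrees of
some of them may drop. We get around this by subtracting a quadratic function
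of the rank from the degree. Only finitely many quotients then matter at each
step.

\begin{theorem}\label{T:ample}
Let $H$ be a connected linear algebraic group and let $V$ be a
finite-dimensional $H$-module. The following are equivalent.
\begin{enumerate}
\item There is an $H$-torsor $E$ on $\PP^1$ such that $E(V)$ is ample.
\item There is a $V$-positive cocharacter of $H$.
\end{enumerate}
More precisely, if $\lambda$ is any $V$-positive cocharacter, then $E$ can be
chosen of type $\lambda$.
\end{theorem}
\begin{proof}
If $E(V)$ is ample, then $\chi\mapsto\deg E(\chi)$ is a linear form on $X^*(H)$
which is positive on $\det Q$ for every non-zero quotient $Q$ of $V$. The group
$X^*(H)$ injects into the character group of a maximal torus, so a positive
multiple of this form is given by a cocharacter.

Conversely, let $\lambda$ be $V$-positive. We may assume that $V\neq 0$. Let
$c$ be as in~\eqref{E:c}. For a torsor $E$ of type $\lambda$ and a subspace
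$W\subseteq V_K$, put
\[
\varphi_E(W)=\deg\sQ_E(W)-(c+1)\bigl(\rk\sQ_E(W)\bigr)^2,\qquad
\Phi(E)=\min_{W\neq V_K}\varphi_E(W).
\]
The minimum exists because the degrees of the quotients of $E(V)$ are bounded
below. If $\Phi(E)>0$, then every summand of $E(V)$ has positive degree and
$E(V)$ is ample. The trivial torsor is of type $\lambda$ and $\Phi$ takes
integer values. It is thus enough to prove that if $\Phi(E)\leq 0$, then $E$
has a modification $E'$ with $\Phi(E')>\Phi(E)$.

Assume that $\Phi(E)\leq 0$. As $\varphi_E(V_K)=0$, the inequality
$\varphi_E(W)\geq\Phi(E)$ then holds for every subspace, including $V_K$. Call
$W\neq V_K$ \emph{critical} if $\varphi_E(W)\leq\Phi(E)+c$. We claim that there
is at most one critical subspace of each codimension.

Suppose that $W_1\neq W_2$ are critical of codimension $j$. Then $W_1\cap W_2$
and $W_1+W_2$ have codimensions $j+e$ and $j-e$ for some $e\geq 1$. The
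intersection of $\sS_E(W_1)$ and $\sS_E(W_2)$ is $\sS_E(W_1\cap W_2)$, and
their sum is a subsheaf of full rank of $\sS_E(W_1+W_2)$. Hence
\[
\deg\sQ_E(W_1\cap W_2)+\deg\sQ_E(W_1+W_2)\leq\deg\sQ_E(W_1)+\deg\sQ_E(W_2).
\]
Since $(j+e)^2+(j-e)^2=2j^2+2e^2$, we obtain
\begin{align*}
2\Phi(E)&\leq\varphi_E(W_1\cap W_2)+\varphi_E(W_1+W_2)\\
&\leq\varphi_E(W_1)+\varphi_E(W_2)-2(c+1)e^2\leq 2\Phi(E)-2.
\end{align*}
This contradiction proves the claim.

Pick a point $a\in\A^1$ that has not been used in the construction of $E$. As
there are only finitely many critical subspaces, we can find $h\in H(k)$ such
that $w(h^{-1}W(a))=\gw(W(a))$ for all of them. Let $E'$ be the modification of
$E$ by $(a,h)$ and let $W\neq V_K$. If $W$ is critical, then
Lemmas~\ref{L:main} and~\ref{L:modification} give
\[
\varphi_{E'}(W)\geq\varphi_E(W)+1>\Phi(E).
\]
If $W$ is not critical, then Lemma~\ref{L:modification} and~\eqref{E:c} give
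\[
\varphi_{E'}(W)\geq\varphi_E(W)-c>\Phi(E).
\]
Thus $\Phi(E')>\Phi(E)$.
\end{proof}

\section{Inseparable coverings}\label{S:insep}

Let $G$ be a connected linear algebraic group. We call a closed subgroup scheme
$H\subseteq G$ \emph{epimorphic} if $\Gamma(G/H,\sO)=k$. In that case every
$H$-fixed vector $v$ of a $G$-module is $G$-fixed, since the morphism
$gH\mapsto gv$ is constant.

\begin{definition}
A smooth closed subgroup $H\subseteq G$ is \emph{separably epimorphic} if it is
epimorphic and the subspaces $\Ad(g)\fh$, for $g\in G(k)$, span $\fg$.
\end{definition}

This is a condition on the variety $G/H$.

\begin{lemma}\label{L:forms}
Let $H\subseteq G$ be smooth and epimorphic, let $X=G/H$ and let
$\fa\subseteq\fg$ be the span of the conjugates of $\fh$. Then there is a
surjection $T_X\to(\fg/\fa)\otimes_k\sO_X$ and
$\Gamma(X,\Omega^1_X)=(\fg/\fa)^\vee$.
\end{lemma}
\begin{proof}
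The action gives a surjection $\fg\otimes_k\sO_X\to T_X$ whose kernel at $gH$
is $\Ad(g)\fh$. This yields the first claim. Dually, $\Gamma(X,\Omega^1_X)$
consists of the elements of $\Gamma(X,\fg^\vee\otimes_k\sO_X)=\fg^\vee$ that
vanish on every $\Ad(g)\fh$.
\end{proof}

\begin{example}\label{E:forms}
In positive characteristic, a smooth epimorphic subgroup need not be separably
epimorphic. Let $P\subseteq\SL_3$ be the stabilizer of the line $ke_1$, let
$\rho\colon P\to\PGL_2$ be given by the action on $k^3/ke_1$ and let $F$ be the
Frobenius endomorphism of $\PGL_2$. Let $H\subseteq G=\SL_3\times\PGL_2$ be the
graph of $F\circ\rho$. All conjugates of $\fh$ lie in
$\mathfrak{sl}_3\oplus 0$.

To see that $H$ is epimorphic, let $v$ be an $H$-fixed vector of a $G$-module.
Let $\alpha$ and $\beta$ be the roots of the unipotent radical of $P$. The
radical $R$ of $P$ is generated by their root groups and the image of
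$\alpha^\vee+\beta^\vee$. It lies in $\ker\rho$, so it fixes $v$, and hence
also every weight component $v_\mu\neq 0$ of $v$ for the diagonal torus of
$\SL_3$. The integers $\langle\mu,\alpha^\vee\rangle$ and
$\langle\mu,\beta^\vee\rangle$ are then non-negative with sum zero. So $v_\mu$
is fixed by a Borel subgroup of each of the two corresponding copies of
$\SL_2$, hence by these copies, hence by $\SL_3$. As $\SL_3\cdot H=G$, the
vector $v$ is $G$-fixed. Applied to $k[G]$, this gives $k[G]^H=k$.
\end{example}

In this example the Frobenius twist can be removed by an isogeny. We now show
that this is always possible.

\begin{lemma}\label{L:finite}
Let $X'\to X$ be a finite, flat and surjective morphism of varieties. If
$\Gamma(X,\sO_X)=k$, then $\Gamma(X',\sO_{X'})=k$.
\end{lemma}
\begin{proof}
A function on $X'$ is a root of its characteristic polynomial, which has
coefficients in $\Gamma(X,\sO_X)=k$. As $X'$ is integral, the function is
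constant.
\end{proof}

\begin{proposition}\label{P:covering}
Let $H\subseteq G$ be an epimorphic subgroup scheme. Then there exist a
connected linear algebraic group $G'$, a connected separably epimorphic
subgroup $H'\subseteq G'$ and a finite, flat and surjective morphism
$G'/H'\to G/H$. In characteristic zero, $H$ itself is separably epimorphic.
\end{proposition}
\begin{proof}
The morphism $G/H^0_\red\to G/H$ is finite, flat and surjective, as can be
checked after base change to $G$. By Lemma~\ref{L:finite} we may thus assume
that $H$ is smooth and connected.

The conjugates of $H$ generate a closed normal subgroup of $G$, which is the
product of finitely many of them~\cite[2.2.7]{Springer}. The quotient by this
subgroup is affine and has only constant functions, so it is trivial. There are
therefore $g_1,\dots,g_n\in G(k)$ such that
\[
\mu\colon H^n\to G,\qquad
(h_1,\dots,h_n)\mapsto(g_1h_1g_1^{-1})\cdots(g_nh_ng_n^{-1})
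\]
is surjective. At every point, the image of the differential of $\mu$,
translated to the identity, is a sum of conjugates of $\fh$. In characteristic
zero, the result follows from generic smoothness.

Assume that $k$ has characteristic $p>0$. Consider the pairs $(\pi,\iota)$
where $\pi\colon G'\to G$ is a bijective isogeny of connected linear algebraic
groups and $\iota\colon H\to G'$ is a homomorphism that lifts the inclusion.
For such a pair, lifting the elements $g_i$ gives a surjective lift
$H^n\to G'$ of $\mu$. Hence $k(G')$ embeds in the algebraic closure of $k(G)$
in $k(H^n)$, which is a finite extension of $k(G)$. We may thus choose a pair
for which $\deg\pi$ is maximal. Let $H'=\iota(H)\cong H$. The morphism
$G'/H'\to G'/\pi^{-1}(H)=G/H$ is finite, flat and surjective, so $H'$ is
epimorphic in $G'$.

Let $\fa\subseteq\fg'$ be the span of the conjugates of $\fh'$. It remains to
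prove that $\fa=\fg'$. The subspace $\fa$ is a $G'$-submodule, hence an ideal.
It is spanned by $p$-Lie subalgebras, hence it is a $p$-Lie subalgebra by
Jacobson's formula. Let $N\subseteq G'$ be the corresponding subgroup scheme of
height at most one~\cite[II, \S7, no.~4]{DG}. It is normalized by $G'(k)$, so
it is normal since $G'$ is smooth. It is contained in the Frobenius kernel of
$G'$ and contains that of $H'$. We obtain homomorphisms
\[
H^{(p)}\xrightarrow{\;j\;}G'/N\xrightarrow{\;q\;}G'^{(p)}
\]
with $q\circ j=\iota^{(p)}$, where $q$ is a bijective isogeny of degree
$p^{\dim\fg'-\dim\fa}$. Base change along the inverse of the Frobenius
automorphism of $k$ turns $q$ into a bijective isogeny $G''\to G'$ of the same
degree, and $j$ into a lift of $\iota$ to $G''$. By the maximality of
$\deg\pi$, this degree is $1$.
\end{proof}

\section{Existence of rational curves}\label{S:curves}

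We will apply Theorem~\ref{T:ample} to $V=\fg/\fh$. The first lemma provides
the cocharacter. The second will be used to deform the induced $G$-torsor to
the trivial one.

\begin{lemma}\label{L:cocharacter}
Let $H\subseteq G$ be connected and separably epimorphic. Then $H$ has a
$(\fg/\fh)$-positive cocharacter $\lambda$ such that
$\langle\psi,\lambda\rangle=0$ for all $\psi\in X^*(G)$.
\end{lemma}
\begin{proof}
Let $T\subseteq H$ be a maximal torus and let $M$ be the cokernel of
$X^*(G)_\Q\to X^*(T)_\Q$. As $Q$ runs through the non-zero quotient $H$-modules
of $\fg/\fh$, the classes of the characters $\det Q$ form a finite subset of
$M$, because each of them is a sum of some of the weights of $\fg/\fh$. If the
convex hull of this subset does not contain $0$, then some linear form on $M$
is positive on it, and a positive multiple of this form is the required
cocharacter.

Otherwise, there are non-zero quotients $Q_1,\dots,Q_r$ with $r\geq 1$,
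positive integers $n_1,\dots,n_r$ and a character $\psi$ of $G$ such that
$\sum_jn_j\det Q_j=\psi$ on $T$. This equality then holds on the connected
group $H$. Regard $Q_j^\vee$ as a subspace of $\fg^\vee$, of dimension $q_j$,
and let $v_j\in\bigwedge^{q_j}\fg^\vee$ generate $\bigwedge^{q_j}Q_j^\vee$. The
vector
\[
v_1^{\otimes n_1}\otimes\dots\otimes v_r^{\otimes n_r}\otimes 1\in
\bigotimes_j\Bigl(\bigwedge\nolimits^{q_j}\fg^\vee\Bigr)^{\otimes n_j}
\otimes k_\psi
\]
is fixed by $H$ and hence by $G$. As it is a non-zero pure tensor, the line
$kv_1$ is $G$-stable, and so is the subspace $Q_1^\vee$. The annihilator of
$Q_1^\vee$ is then a proper $G$-submodule of $\fg$ that contains $\fh$. This
contradicts the assumption on $H$.
\end{proof}

\begin{lemma}\label{L:homotopy}
Let $\lambda$ be a cocharacter of a connected linear algebraic group $G$ such
that $\langle\psi,\lambda\rangle=0$ for all $\psi\in X^*(G)$. Then there exist
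an integer $n\geq 1$ and a morphism of varieties
$\Lambda\colon\Gm\times\A^1\to G$ such that $\Lambda(z,1)=\lambda(z)^n$ and
$\Lambda(z,0)$ is independent of $z$.
\end{lemma}
\begin{proof}
The unipotent radical $R$ of $G$ is an iterated extension of additive groups
and $G/R$ is affine. Hence $G$ is isomorphic to $(G/R)\times\A^N$ as a variety
over $G/R$. The second factor can be contracted linearly, so we may assume that
$G$ is reductive.

The hypothesis now says that $\lambda$ lies in the rational span of the coroots
of a maximal torus. A positive multiple of $\lambda$ is thus a sum of coroots.
Since the morphisms $\Lambda$ can be multiplied pointwise, it is enough to
treat the coroot of $\SL_2$, with $n=1$. Let $u_+(x)$ and $u_-(x)$ be the upper
and lower unipotent matrices with off-diagonal entry $x$. Then
\[
\Lambda(z,s)=u_+(sz)\,u_-(-sz^{-1})\,u_+(sz)\,u_+(-s)\,u_-(s)\,u_+(-s)
\]
satisfies $\Lambda(z,0)=1$ and $\Lambda(z,1)=\diag(z,z^{-1})$.
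\end{proof}

\begin{theorem}\label{T:very-free}
Let $G$ be a connected linear algebraic group, let $H\subseteq G$ be a smooth
closed subgroup and let $X=G/H$. The following are equivalent.
\begin{enumerate}
\item $H$ is separably epimorphic.
\item $\Gamma(X,\sO_X)=k$ and $\Gamma(X,\Omega^1_X)=0$.
\item There is a very free morphism $\PP^1\to X$.
\end{enumerate}
In characteristic zero, these conditions hold if and only if $H$ is epimorphic.
\end{theorem}
\begin{proof}
The equivalence of (i) and (ii) is Lemma~\ref{L:forms}, and the last statement
is part of Proposition~\ref{P:covering}. If (iii) holds, then $H$ is epimorphic
by Proposition~\ref{P:interpolation} and $T_X$ has no non-zero trivial quotient
bundle. This gives (i) by Lemma~\ref{L:forms}.

Assume (i). The morphism $G/H^0\to X$ is finite and \'etale, so by
Lemma~\ref{L:finite} we may assume that $H$ is connected. Choose $\lambda$ as
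in Lemma~\ref{L:cocharacter}. After replacing it with a positive multiple, we
have a morphism $\Lambda\colon\Gm\times\A^1\to G$ such that
$\Lambda(z,1)=\lambda(z)$ and $\Lambda(z,0)$ is constant
(Lemma~\ref{L:homotopy}). By Theorem~\ref{T:ample}, there is an $H$-torsor $E$
of type $\lambda$, given by pairs $(a_i,h_i)$, such that $E(\fg/\fh)$ is ample.

Apply Construction~\ref{C:gluing} to the group $G$ and the morphisms
\[
\gamma_i\colon U\times\A^1\to G,\qquad(t,s)\mapsto h_i\Lambda(t-a_i,s)^{-1}.
\]
This gives a $G$-torsor $P$ on $C=\PP^1\times\A^1$. Its fiber $P_1$ is
$E\times^HG$. Its fiber $P_0$ is trivial, since the $\gamma_i$ are constant for
$s=0$ and the section $e_0$ therefore extends to $\PP^1$. Let $Y=P\times^GX$.
Both $P$ and $Y$ are smooth and quasi-projective over $C$, because every
homogeneous space of $G$ embeds equivariantly in the projective space of a
$G$-module. We apply Lemma~\ref{L:sections} to each of them, with $S=\A^1$ and
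$B=\emptyset$.

A section $\tau$ of $P_0$ has $N_\tau\cong\fg\otimes_k\sO_{\PP^1}$, so
$H^1(\PP^1,N_\tau)=0$. It follows that $P_s$ has a section, and is thus
trivial, for all $s$ in a dense open subset of $\A^1$.

The base point of $X$ is fixed by $H$ and has tangent space $\fg/\fh$. It
defines a section $\sigma$ of $Y_1=E\times^HX$ with $N_\sigma=E(\fg/\fh)$. This
bundle is ample, so $H^1(\PP^1,N_\sigma)=0$. Since ampleness is an open
condition, $Y_s$ has a section $\sigma'$ with $N_{\sigma'}$ ample for all $s$
in a dense open subset of $\A^1$.

Choose $s$ in both open subsets. Then $Y_s\cong\PP^1\times X$ over $\PP^1$, and
$\sigma'$ is the graph of a morphism $f\colon\PP^1\to X$ with
$f^*T_X\cong N_{\sigma'}$. Thus $f$ is very free.
\end{proof}

\begin{proof}[Proof of the main theorem]
Assume (i). Proposition~\ref{P:covering} and Theorem~\ref{T:very-free} give a
finite, flat and surjective morphism $\pi\colon X'\to X$, where $X'$ is a
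homogeneous space that admits a very free morphism from $\PP^1$. To obtain
(ii), lift the points $x_i$ to $X'$, apply Proposition~\ref{P:interpolation}
and compose with $\pi$. To obtain (iii), apply Proposition~\ref{P:bound} to
$\pi^*\sF$ and use that $\Gamma(X,\sF)$ injects into $\Gamma(X',\pi^*\sF)$.

Condition (ii) implies (i) because regular functions on $\PP^1$ are constant.
Condition (iii) implies (i) because a finite-dimensional domain over $k$ equals
$k$.
\end{proof}

\section{Applications}\label{S:applications}

The first application answers the question of Bien and Borel over an arbitrary
field, without smoothness or connectedness assumptions.

\begin{theorem}\label{T:induction}
Let $G$ be an affine group scheme of finite type over an arbitrary field $k$
and let $H\subseteq G$ be a closed subgroup scheme such that $k[G]^H=k$. Then
$\Gamma(G/H,\sF)$ is finite-dimensional for every vector bundle $\sF$ on $G/H$.
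In particular, $\ind_H^GM$ is finite-dimensional for every finite-dimensional
$H$-module $M$.
\end{theorem}
\begin{proof}
The module $\ind_H^GM$ is the space of sections of the vector bundle
$G\times^HM$ on $X=G/H$~\cite[I.5.12]{Jantzen}, so it is enough to prove the
first statement. By flat base change, we may assume that $k$ is algebraically
closed. Since $\Gamma(X,\sO_X)=k$, the scheme $X$ is connected and $X_\red$ is
a homogeneous space of $G^0_\red$.

Every function $u$ on $X_\red$ is constant. In characteristic zero this holds
because $X$ is reduced. In characteristic $p$ it holds because $u^{p^e}$ lifts
to $X$ for large $e$. The main theorem therefore applies to $X_\red$.

Let $\sN$ be the nilradical of $\sO_X$. The coherent sheaves $\sN^i/\sN^{i+1}$
on $X_\red$ are $G^0_\red$-equivariant, hence locally free. The finite
filtration of $\sF$ by the subsheaves $\sN^i\sF$ thus has graded pieces that
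are vector bundles on $X_\red$. Each of them has a finite-dimensional space of
sections, and hence so has $\sF$.
\end{proof}

From now on $k$ is again algebraically closed and $G$ is a connected linear
algebraic group. Since one curve serves for all bundles, the proof also gives a
uniform estimate. No finite generation of section rings is involved.

\begin{corollary}
Let $H\subseteq G$ be an epimorphic subgroup scheme, let $X=G/H$ and let
$d=\dim X$. Then there is a homomorphism $\delta\colon\Pic(X)\to\mathbb{Z}$
such that every line bundle $\sL$ with a non-zero section satisfies
$\delta(\sL)\geq 0$ and
\[
\dim_k\Gamma(X,\sL)\leq\binom{\delta(\sL)+d}{d}.
\]
In particular, $\dim_k\Gamma(X,\sL^{\otimes n})=O(n^d)$ for every line bundle
$\sL$.
\end{corollary}
\begin{proof}
Let $\pi\colon X'\to X$ be as in the proof of the main theorem and let
$f\colon\PP^1\to X'$ be very free. Put $\delta(\sL)=\deg f^*\pi^*\sL$ and apply
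Proposition~\ref{P:bound}.
\end{proof}

The last application concerns arbitrary homogeneous spaces. It shows that
complete rational curves are the only obstruction to separating points by
regular functions.

\begin{theorem}\label{T:affinization}
Let $H\subseteq G$ be a closed subgroup scheme and let $X=G/H$.
\begin{enumerate}
\item Two points $x,y\in X$ lie in the image of a morphism $\PP^1\to X$ if and
  only if $u(x)=u(y)$ for every $u\in\Gamma(X,\sO_X)$.
\item $X$ is quasi-affine if and only if every morphism $\PP^1\to X$ is
  constant.
\end{enumerate}
\end{theorem}
\begin{proof}
In both statements the ``only if'' part is clear. The morphism
$G/H_\red\to X$ is finite, flat and bijective. Taking norms of functions, we
see that the same pairs of points are separated by functions on the two spaces,
and that $X$ is quasi-affine if $G/H_\red$ is. We may thus assume that $H$ is
smooth.

We use the observable hull of $H$, as in~\cite{BB1,Brion}. This is the reduced
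closed subgroup $L\supseteq H$ of those elements that fix every function in
$k[G]^H$ under right translation. Finitely many functions suffice to define
$L$, so it is the reduced stabilizer of a vector in a finite-dimensional
$G$-module. By the theorem of
Bia{\l}ynicki-Birula--Hochschild--Mostow~\cite{BHM} (see
also~\cite[\S2]{Grosshans}), the variety $G/L$ is then quasi-affine and every
finite-dimensional $L$-module is an $L$-submodule of a $G$-module.

An $H$-fixed vector of a $G$-module is $L$-fixed, because its matrix
coefficients lie in $k[G]^H$. By the previous paragraph the same holds for
$H$-fixed vectors of $L$-modules. Hence $k[L]^H=k$. In particular $L/H$ is
connected, so it is a homogeneous space of $L^0$, and the main theorem applies
to it.

If no function separates $x$ and $y$, then they have the same image in the
quasi-affine variety $G/L$. They thus lie in a translate of $L/H$ and are
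joined by a morphism from $\PP^1$. This proves (i). If every morphism
$\PP^1\to X$ is constant, then $L/H$ is a point. Hence $X=G/L$ is quasi-affine,
which proves (ii).
\end{proof}

\end{document}
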